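\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\Rect}{\mathrm{Rect}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title{\bf Corrected kernel principal component analysis for learning multinomial mixtures in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper shows that any mixture of $k$ multinomial distributions can be learned to total variation error $\ve$ in time polynomial in $k$, the alphabet size, the document length and $1/\ve$. We assume no separation, no linear independence and no lower bound on the weights. Earlier algorithms of this generality take time exponential in $k$. The method applies corrected kernel principal component analysis (CKPCA) to longer and longer blocks of words, and a Newton-type identity keeps its errors from accumulating. More generally, it learns any mixture of $k$ product distributions from pairs of observations that share a component. As a consequence, the mixing distribution can be recovered to transportation distance $\ve$ in polynomial time from documents of length $O(\ve^{-2}\log k)$. We prove that this length is necessary for a sample size polynomial in $k$.
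\end{abstract}

\noindent{\it Keywords:} Density estimation; Dimension reduction; Grouped observations; Kernel principal component analysis; Mixture model; Topic model.

\section{Introduction}

The multinomial mixture is a basic model for grouped categorical data. Each observation, called a document, consists of $N$ words drawn independently from one of $k$ unknown distributions on an alphabet of size $m$. The model is used in text classification (Nigam et al., 2000), collaborative filtering (Kleinberg and Sandler, 2008) and the study of heterogeneous populations (Tian et al., 2017). A covering argument shows that polynomially many documents determine its law in total variation. The question is whether the law can also be found in polynomial time.

Several methods are available when the components are few or well conditioned. Anandkumar et al.\ (2012) gave a spectral algorithm for linearly independent components. Without such an assumption, length $2k-1$ is needed for identifiability (Rabani et al., 2014; Vandermeulen and Scott, 2019). Rabani et al.\ (2014), Li et al.\ (2015) and Fan and Li (2023) recover arbitrary components at that length, at a cost exponential in $k$. One may instead regard a document as a draw from a mixture of product distributions. For binary words, Feldman et al.\ (2008) and Chen and Moitra (2019) then give running times with exponents $O(k^3)$ and $O(k^2)$. That route cannot be made polynomial by statistical query algorithms, which need $N^{\Omega(\sqrt k)}$ queries or comparable precision for general product mixtures (Chen and Moitra, 2019).

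For many components, progress has centered on Gaussian location mixtures. Diakonikolas and Kane (2020) obtained quasi-polynomial time. Liu and Li (2022) obtained polynomial time under polylogarithmic separation, also for translates of a Poincar\'e distribution. Diakonikolas and Kane (2024) did so for means in a ball of radius $O(\sqrt{\log k})$. Recently, Do and Dao (2026) gave a Gaussian density estimator whose cost is polynomial jointly in $k$. These results do not cover multinomials, whose noise depends on the component and is far from Gaussian for rare words. To our knowledge, no algorithm with subexponential dependence on $k$ was known for arbitrary multinomial mixtures.

Our starting point is an idea of Yu et al.\ (2023) from change point detection. They map the data to a feature space and subtract from the total covariance a pooled covariance computed within short blocks. The remaining operator has low rank, and its range carries all differences between the underlying distributions. Its version for single words is familiar in topic models (Anandkumar et al., 2012; Rabani et al., 2014). We need it for features of long strings, and these features must themselves be learned from shorter strings. Recursive projections of this kind appear in Liu and Li (2022) and Diakonikolas and Kane (2024). The obstacle is that, in total variation, each projection can magnify the errors of all earlier ones.

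This paper removes the obstacle and answers the question affirmatively. Before each application of CKPCA, we enlarge the feature space so that all first-order effects of earlier errors cancel. The cancellation is a form of the Newton iteration for matrix inversion (Schulz, 1933), which has also been used to reduce errors in derandomization (Ahmadinejad et al., 2020; Cohen et al., 2021). After each application, we select a well-conditioned basis of probability distributions using the barycentric spanners of Awerbuch and Kleinberg (2008). Liu and Moitra (2025) used such spanners to learn low-rank sequence models from conditional queries. Our algorithm uses only random samples.

Section 2 studies one CKPCA step. Section 3 iterates it to learn mixtures of product distributions from pairs. Section 4 treats multinomial and Poisson mixtures and determines the document length needed to recover the mixing distribution. Section 5 discusses limitations. All proofs are in the Supplementary Materials at the end of the paper.

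\section{Corrected kernel principal component analysis on a block}

Write $[m]=\{1,\dots,m\}$. For a function $f$ on a finite set, let $\|f\|=\sum_x|f(x)|$, so that $\TV(P,Q)=\|P-Q\|/2$. Vector norms are written $|c|_1$, $|c|_2$ and $|c|_\infty$.

Let $Z\in[k]$ be a hidden label with probabilities $w_1,\dots,w_k$, and let $P_z=p_{z,1}\otimes\cdots\otimes p_{z,d}$ be arbitrary product distributions on $[m]^d$. We observe independent copies of a pair $(X,X')$ with law
\begin{equation}\label{model}
P^{pair}=\sum_{z=1}^k w_z\,P_z\otimes P_z .
\end{equation}
The two halves of a document form such a pair. For an interval $I\subseteq[d]$, let $P_{z,I}=\bigotimes_{s\in I}p_{z,s}$. Throughout, we set
\[
K=\max\{k,m,d,2\},\qquad L=128K^{10}.
\]

The components need not be identifiable, so we do not try to estimate them. We look for a short list of distributions whose span nearly contains them.

\begin{definition}
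A dictionary on $I$ is a list $G=(G_1,\dots,G_D)$ of probability distributions on $[m]^I$. It $(A,\eta)$-represents a distribution $P$ if some $c\in\mathbb R^D$ satisfies $|c|_1\le A$ and $\|P-c\cdot G\|\le\eta$, where $c\cdot G=\sum_jc_jG_j$.
\end{definition}

A dictionary defines a bounded feature map and a Gram matrix:
\[
S=\sum_{j=1}^DG_j,\qquad \psi(x)=\frac{G(x)}{S(x)}\in[0,1]^D,\qquad \Gamma=\sum_xS(x)\psi(x)\psi(x)^\top ,
\]
with $\psi(x)=0$ if $S(x)=0$. The associated kernel is $\langle\psi(x),\psi(x')\rangle$. Its mean embedding controls the distance between combinations of dictionary elements.

\begin{prop}\label{embed}
For every $c\in\mathbb R^D$, we have $\|c\cdot G\|^2\le D\,|c|_1|\Gamma c|_\infty$. If $\|P-c\cdot G\|\le\eta$, then $|E_P\psi-\Gamma c|_\infty\le\eta$.
\end{prop}

Put $Y=\psi(X_I)$, $Y'=\psi(X'_I)$ and $\mu_z=E(Y\mid Z=z)$. Following Yu et al.\ (2023), with blocks of size two and without centering, define
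\[
M=E(YY^\top),\qquad \Sigma_{pooled}=\tfrac12E\{(Y-Y')(Y-Y')^\top\}.
\]
Given $Z$, the vectors $Y$ and $Y'$ are independent with the same law. Hence the corrected operator is
\begin{equation}\label{delta}
\Delta=M-\Sigma_{pooled}=E(YY'^\top)=\sum_{z=1}^kw_z\mu_z\mu_z^\top .
\end{equation}
From $n$ pairs we estimate it by $\hat\Delta=(2n)^{-1}\sum_{i}(Y_iY_i'^\top+Y_i'Y_i^\top)$.

\begin{prop}\label{pca}
Suppose $\|\hat\Delta-\Delta\|_{op}\le\delta$. Let $\Pi$ be the orthogonal projection onto a subspace of dimension at most $k$ such that $v^\top\hat\Delta v\le\lambda_{k+1}(\hat\Delta)+\delta$ for every unit vector $v$ with $\Pi v=0$. Then $|\mu_z-\Pi\mu_z|_2\le\sqrt{3\delta/w_z}$ whenever $w_z>0$.
\end{prop}

Here $\lambda_{k+1}$ is the $(k+1)$th largest eigenvalue, and we take $\Pi$ to be the identity if $D\le k$. The leading eigenspace qualifies. The slack $\delta$ allows a rational approximation to it.

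We also need to turn a signed function $f$ on $[m]^\ell$ into a distribution. For a prefix $y$, let $f(y)$ be the sum of $f$ over all strings that begin with $y$. Define $\Rect(f)$ through its conditional probabilities
\begin{equation}\label{rect}
Q(u\mid y)=\frac{f(yu)_+}{\sum_{v\in[m]}f(yv)_+},\qquad u\in[m],
\end{equation}
taken to be uniform if the denominator vanishes. Given a precision $\eta$, each conditional distribution is then rounded by a fixed rule to one with $O(\log(m\ell/\eta))$ binary digits, at distance at most $\eta/\ell$. The rounding is part of the definition.

\begin{prop}\label{rectprop}
For every distribution $P$ on $[m]^\ell$, we have $\|\Rect(f)-P\|\le2\ell\|f-P\|+\eta$.
\end{prop}

We can now describe the CKPCA step. Its inputs are a dictionary $G$ of size $D\le L$, a precision $\eta\in(0,1/2]$ and a weight threshold $w_0\in(0,1)$.
\begin{enumerate}
\item From $n$ fresh pairs, compute $\hat\Delta$ and a projection $\Pi$ as in Proposition \ref{pca}, with $\delta=w_0\eta^2/3$.
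\item Simulate $U_1,\dots,U_n$ from $S/D$ and put
\[
\hat\Gamma=\frac Dn\sum_{i=1}^n\psi(U_i)\psi(U_i)^\top,\qquad \hat\nu(c)=\frac Dn\sum_{i=1}^n|c\cdot\psi(U_i)| .
\]
\item Form the polytope
\[
\mathcal C=\Big\{c:\ |c|_1\le L,\ \ \sum_jc_j\ge1-\eta,\ \ \hat\nu(c)\le1+2\eta,\ \ |\hat\Gamma c-\Pi\hat\Gamma c|_\infty\le L\eta\Big\}.
\]
Find at most $k$ points $c^1,c^2,\ldots\in\mathcal C$ such that every $c\in\mathcal C$ satisfies
\begin{equation}\label{span}
\Pi\hat\Gamma c=\sum_j\alpha_j\,\Pi\hat\Gamma c^j\quad\text{for some }\alpha_j\in[-2,2].
\end{equation}
\item Return the distributions $\Rect(c^j\cdot G)$, or the uniform distribution if no point was selected.
\end{enumerate}

\begin{theorem}\label{compress}
For some $n=\poly(L,1/\eta,1/w_0,\log(1/\beta))$, the following holds with probability at least $1-\beta$. For every $z$ such that $w_z\ge w_0$ and $G$ $(L,\eta)$-represents $P_{z,I}$, the returned dictionary $(2k,\,2L^{5/2}\sqrt\eta)$-represents $P_{z,I}$.
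\end{theorem}

\begin{remark}
The correction is what reduces the dictionary to $k$ elements. The matrix $\Sigma_{pooled}$ can have rank of order $D$, so the leading $k$ eigenvectors of $M$ may miss the vectors $\mu_z$. Theorem \ref{compress} needs no eigenvalue gap. Components of small weight occupy at most $k$ directions and do not affect the guarantee for the others.
\end{remark}

\begin{remark}
The theorem alone does not give a polynomial algorithm. If we multiplied the dictionaries of two half intervals and compressed the result, an error $\xi$ would become $\poly(K)\sqrt\xi$. Even a loss of $\poly(K)\,\xi$ would be superpolynomial after $\log_2d$ levels.
\end{remark}

\section{Iterative CKPCA for mixtures of product distributions}

We build a dictionary $\mathcal D_I$ for every interval $I$, in order of increasing length. For the empty interval it consists of the constant $1$. For a single coordinate it consists of the point masses $\mathbf 1_u$, $u\in[m]$. Both $(1,0)$-represent every distribution.

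Let $I=[a,b]$ have length at least two, and suppose dictionaries are given on its proper subintervals. Define the enlargement $(\mathcal E\mathcal D)_I$ as the list of all products
\begin{align*}
&Q\otimes\mathbf 1_u\otimes Q', &&Q\in\mathcal D_{[a,s-1]},\ u\in[m],\ Q'\in\mathcal D_{[s+1,b]},\ a\le s\le b,\\
&Q\otimes Q', &&Q\in\mathcal D_{[a,s]},\ Q'\in\mathcal D_{[s+1,b]},\ a\le s<b .
\end{align*}
For $|I|\le1$, put $(\mathcal E\mathcal D)_I=\mathcal D_I$. Using all cut points at once squares the error.

\begin{prop}\label{newton}
Let $A\ge1$. Suppose that, for every $J\subsetneq I$, the dictionary $\mathcal D_J$ has at most $B$ elements and $(A,\xi)$-represents $P_{z,J}$. Then $(\mathcal E\mathcal D)_I$ has at most $2dmB^2$ elements and $(2dA^2,\,2d\xi^2)$-represents $P_{z,I}$.
\end{prop}

Two enlargements raise the error to the fourth power. This outweighs both the square root and the polynomial factor in Theorem \ref{compress}. The resulting procedure is Algorithm \ref{alg}.

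\begin{algorithm}[htb]
\caption{Iterative CKPCA.}\label{alg}
\begin{algorithmic}[1]
\REQUIRE Pairs from (\ref{model}); $\xi=\ve^2/L^4$, $\eta=L\xi^4$, $w_0=\xi/k$, $\gamma=4\xi$.
\STATE For each interval $I$ with $|I|\ge2$, in order of increasing length, apply the CKPCA step to $(\mathcal E\mathcal E\mathcal D)_I$ and call the result $\mathcal D_I$.
\STATE Form the dictionary $H=\{Q\otimes Q':Q,Q'\in\mathcal D_{[d]}\}$, with feature map $\psi_H$ and Gram matrix $\Gamma_H$.
\STATE From fresh data, compute the sample mean $\hat\mu$ of $\psi_H(X,X')$. By simulation, compute an estimate $\hat\Gamma_H$ of $\Gamma_H$.
\STATE Find $\hat c$ with $|\hat c|_1\le L$ and $|\hat\Gamma_H\hat c-\hat\mu|_\infty\le3\gamma$.
\ENSURE $\hat Q=\Rect(\hat c\cdot H)$.
\end{algorithmic}
\end{algorithm}

Call a distribution on strings \emph{explicit} if it comes with a description from which one can, in polynomial time, draw samples and compute the probability of any prefix and the conditional law of the next symbol.

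\begin{theorem}\label{pairs}
Let $\ve,\beta\in(0,1)$. Under model (\ref{model}), Algorithm \ref{alg} uses $\poly(k,m,d,1/\ve,\log(1/\beta))$ pairs and time. With probability at least $1-\beta$, it returns an explicit distribution $\hat Q$ with $\TV(\hat Q,P^{pair})\le\ve$.
\end{theorem}

\begin{remark}
The first $d$ coordinates of $\hat Q$ estimate $\sum_zw_zP_z$. Thus a second draw from the same component removes the $d^{\Omega(\sqrt k)}$ statistical query barrier of Chen and Moitra (2019).
\end{remark}

\section{Multinomial mixtures}

\subsection{Density estimation}

Let $p_1,\dots,p_k$ be arbitrary distributions on $[m]$. A document of length $N$ has law $P_N=\sum_zw_zp_z^{\otimes N}$. The next theorem is the main result.

\begin{theorem}\label{main}
Let $N\ge1$ and $\ve,\beta\in(0,1)$. There is an algorithm that uses $\poly(k,m,N,1/\ve,\log(1/\beta))$ documents of length $N$ and the same order of time. With probability at least $1-\beta$, it returns an explicit distribution $\hat Q$ with $\TV(\hat Q,P_N)\le\ve$.
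\end{theorem}

\subsection{Recovery of the mixing distribution}

Let $\vartheta$ be the measure with mass $w_z$ at $p_z$. As in Li et al.\ (2015), we use the transportation distance. Thus $W(\vartheta,\vartheta')$ is the minimum of $E\,\TV(p,p')$ over all couplings of $p\sim\vartheta$ and $p'\sim\vartheta'$.

\begin{theorem}\label{transport}
(i) With the resources of Theorem \ref{main}, one can compute a finitely supported measure $\hat\vartheta$ such that, with probability at least $1-\beta$,
\[
W(\hat\vartheta,\vartheta)\le\sqrt{\frac{\log k}{2N}}+\ve .
\]
(ii) For every $a>0$ there is $c_a>0$ with the following property. Let $k\ge2$, $m\ge4\log_2k$, $0<\ve\le1/20$ and $N\le c_a\ve^{-2}\log k$. No estimator based on at most $k^a$ documents achieves $W(\hat\vartheta,\vartheta)\le\ve$ with probability at least $2/3$ for all $\vartheta$ with at most $k$ atoms.
\end{theorem}

So length of order $\ve^{-2}\log k$ suffices for polynomial time, and it is necessary for a sample size polynomial in $k$. Part (ii) is a discrete counterpart of the Gaussian separation bound of Regev and Vijayaraghavan (2017).

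\subsection{Poisson mixtures}

Some models supply their own pairs.

\begin{corollary}\label{poisson}
Consider a mixture of $k$ distributions on $\mathbb N^d$, each having independent Poisson coordinates with means at most $\Lambda$. From ordinary unpaired observations, and in time $\poly(k,d,\Lambda,1/\ve,\log(1/\beta))$, one can construct a sampler that is within total variation distance $\ve$ of the mixture with probability at least $1-\beta$.
\end{corollary}

A Gaussian observation $V\sim N(\mu_z,I)$ can likewise be split into the independent vectors $V+T$ and $V-T$, where $T\sim N(0,I)$ is simulated. Polynomial-time density estimation in the Gaussian case is due to Do and Dao (2026), and we do not pursue it.

\section{Conclusion}

This paper shows that arbitrary multinomial mixtures can be learned in polynomial time, and it identifies the document length needed to recover their components from polynomially many documents. CKPCA keeps the dimension at $k$ on every block of words, and the enlargement step prevents errors from building up across blocks.

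The method has two main limitations. The degree of the polynomial is very large, so the result concerns complexity and is not yet a practical procedure. Also, the estimate $\hat Q$ is a sequential model and need not be a mixture of $k$ multinomials. It remains open whether a near-optimal sample size or a proper estimate can be achieved in polynomial time.

\appendix
\section*{Supplementary Materials}
\renewcommand{\theequation}{S.\arabic{equation}}
\setcounter{equation}{0}

\subsection*{S.1\quad Proofs of Propositions \ref{embed}--\ref{rectprop}}

\begin{proof}[Proof of Proposition \ref{embed}]
We have $c\cdot G=S\,(c\cdot\psi)$ and $\sum_xS(x)=D$. By the Cauchy--Schwarz inequality,
\[
\|c\cdot G\|^2\le D\sum_xS(x)\{c\cdot\psi(x)\}^2=D\,c^\top\Gamma c\le D\,|c|_1|\Gamma c|_\infty .
\]
Also $E_P\psi-\Gamma c=\sum_x(P-c\cdot G)(x)\,\psi(x)$, and each coordinate of $\psi$ lies in $[0,1]$.
\end{proof}

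\begin{proof}[Proof of Proposition \ref{pca}]
By (\ref{delta}), $\Delta$ is positive semidefinite with rank at most $k$. Weyl's inequality gives $\lambda_{k+1}(\hat\Delta)\le\delta$. For a unit vector $v$ with $\Pi v=0$,
\[
w_z\langle v,\mu_z\rangle^2\le v^\top\Delta v\le v^\top\hat\Delta v+\delta\le3\delta .
\]
Take the supremum over $v$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rectprop}]
For nonnegative vectors $g\neq0$ and $h$,
\begin{equation}\label{normalize}
|g|_1\,\Big|\frac g{|g|_1}-\frac h{|h|_1}\Big|_1\le|g-h|_1+\big||g|_1-|h|_1\big|\le2|g-h|_1 .
\end{equation}
The final bound also holds if $h=0$ and $h/|h|_1$ is replaced by any probability vector. Let $Q=\Rect(f)$. Replacing the conditionals of $P$ by those of $Q$ one at a time gives
\[
\|Q-P\|\le\sum_{t=0}^{\ell-1}\sum_{y\in[m]^t}P(y)\,\|Q(\cdot\mid y)-P(\cdot\mid y)\| .
\]
Apply (\ref{normalize}) with $g=(P(yu))_u$ and $h=(f(yu)_+)_u$. The inner sum is at most
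\[
2\sum_{y,u}|P(yu)-f(yu)_+|+\eta/\ell\le2\|P-f\|+\eta/\ell ,
\]
because $P\ge0$ and marginalization does not increase $\|\cdot\|$.
\end{proof}

\subsection*{S.2\quad Proof of Theorem \ref{compress}}

\emph{Existence of the spanner.} We use the following result of Awerbuch and Kleinberg (2008). Suppose a compact set spans $\mathbb R^r$ and linear functions can be optimized over it. Then $O(r^2\log(r+1))$ optimizations yield $r$ of its points such that every point of the set is a linear combination of them with coefficients in $[-2,2]$.

Apply this to $\Pi\hat\Gamma\mathcal C$ within its linear span, which has dimension at most $k$. The span is found first, by optimizing in both signs along directions orthogonal to the points found so far. Each optimization is a linear program of polynomial size. This gives (\ref{span}).

\emph{The good event.} For the stated $n$, with probability at least $1-\beta$,
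\begin{equation}\label{good}
\|\hat\Delta-\Delta\|_{op}\le\delta,\qquad \max_{i,j}|\hat\Gamma_{ij}-\Gamma_{ij}|\le\frac\eta L,\qquad \sup_{|c|_1\le L}\big|\hat\nu(c)-\|c\cdot G\|\big|\le\eta .
\end{equation}
The first two bounds follow from Hoeffding's inequality, applied entrywise to unbiased averages of variables in $[0,1]$ and $[0,D]$.

For the third, $\hat\nu(c)$ is an average of variables in $[0,DL]$ with mean $\|c\cdot G\|$. Both functions of $c$ are $D$-Lipschitz for $|\cdot|_1$. It suffices to apply Hoeffding's inequality with accuracy $\eta/2$ on an $\eta/(4D)$-net of the ball, which has at most $(1+8DL/\eta)^D$ points. Assume (\ref{good}) from now on.

\emph{The true coefficients are feasible.} Let $w_z\ge w_0$, and let $c^*$ satisfy $|c^*|_1\le L$ and $\|P_{z,I}-c^*\cdot G\|\le\eta$. Then
\[
\sum_jc^*_j=\sum_x(c^*\cdot G)(x)\ge1-\eta,\qquad \hat\nu(c^*)\le\|c^*\cdot G\|+\eta\le1+2\eta .
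\]
Proposition \ref{embed} and (\ref{good}) give $|\hat\Gamma c^*-\mu_z|_\infty\le2\eta$. Proposition \ref{pca} gives $|\mu_z-\Pi\mu_z|_2\le\eta$. Therefore
\[
|\hat\Gamma c^*-\Pi\hat\Gamma c^*|_2\le2\sqrt D\,\eta+\eta\le L\eta ,
\]
and $c^*\in\mathcal C$.

\emph{The selected functions nearly span the component.} Take $\alpha_j$ from (\ref{span}) for $c^*$, so that $\sum_j|\alpha_j|\le2k$. Put $h=c^*-\sum_j\alpha_jc^j$. Then $|h|_1\le(2k+1)L\le L^2$ and $\Pi\hat\Gamma h=0$. The last constraint of $\mathcal C$ now gives
\[
|\hat\Gamma h|_\infty=|\hat\Gamma h-\Pi\hat\Gamma h|_\infty\le(2k+1)L\eta .
\]
By (\ref{good}), $|\Gamma h|_\infty\le(2k+1)(L+1)\eta\le L^2\eta$. Proposition \ref{embed} yields
\begin{equation}\label{hbound}
\|h\cdot G\|\le L^{5/2}\sqrt\eta .
\end{equation}

\emph{Rectification changes them little.} Let $f=c^j\cdot G$. Since $c^j\in\mathcal C$, we have $\sum_xf(x)\ge1-\eta$ and $\|f\|\le1+3\eta$. Hence $\|f_-\|\le2\eta$ and $\big|\|f_+\|-1\big|\le3\eta$. So $f$ is within $5\eta$ of the distribution $f_+/\|f_+\|$. By Proposition \ref{rectprop},
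\[
\|\Rect(f)-f\|\le10d\eta+\eta+5\eta\le16d\eta .
\]
Combining this with (\ref{hbound}),
\[
\Big\|P_{z,I}-\sum_j\alpha_j\Rect(c^j\cdot G)\Big\|\le\eta+L^{5/2}\sqrt\eta+32kd\eta\le2L^{5/2}\sqrt\eta .\qquad\qed
\]

\subsection*{S.3\quad Proof of Proposition \ref{newton}}

The size bound is immediate. Omit the index $z$. For $J\subsetneq I$, let $f_J$ be the approximation of $P_J$ from $\mathcal D_J$, and let $r_J=P_J-f_J$. Take $f_\emptyset=1$ and $r_\emptyset=0$. Define
\[
F=\sum_{s=a}^bf_{[a,s-1]}\otimes p_s\otimes f_{[s+1,b]}-\sum_{s=a}^{b-1}f_{[a,s]}\otimes f_{[s+1,b]} .
\]
Since $p_s$ is a convex combination of point masses, $F$ is a combination of elements of $(\mathcal E\mathcal D)_I$ with coefficient norm at most $2dA^2$.

Substitute $f_J=P_J-r_J$ and expand. The terms without a residual contribute $|I|P_I-(|I|-1)P_I=P_I$. In each of the two sums, the terms with exactly one residual add up to
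\[
-\sum_{s=a}^{b-1}\big(r_{[a,s]}\otimes P_{[s+1,b]}+P_{[a,s]}\otimes r_{[s+1,b]}\big).
\]
For the first sum this uses $r_\emptyset=0$ and the product form of $P_I$. These terms cancel, leaving
\[
F-P_I=\sum_{s=a}^br_{[a,s-1]}\otimes p_s\otimes r_{[s+1,b]}-\sum_{s=a}^{b-1}r_{[a,s]}\otimes r_{[s+1,b]} .
\]
The norm $\|\cdot\|$ is multiplicative under tensor products, so $\|F-P_I\|\le2d\xi^2$.\qed

\subsection*{S.4\quad Proof of Theorem \ref{pairs}}

\emph{Induction on intervals.} Call $z$ heavy if $w_z\ge w_0$. Run each CKPCA step with failure probability $\beta/(2d^2)$. Each step uses fresh data, so Theorem \ref{compress} applies conditionally on the past. With probability at least $1-\beta/2$, all steps succeed. On this event we claim that
\begin{equation}\label{invariant}
\mathcal D_I\text{ has at most }K\text{ elements and }(2k,\xi)\text{-represents }P_{z,I}\text{ for all heavy }z .
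\end{equation}
This is clear for $|I|\le1$. Suppose it holds for all proper subintervals of $I$, and fix a heavy $z$.

By Proposition \ref{newton}, for each $J\subsetneq I$ the dictionary $(\mathcal E\mathcal D)_J$ has at most $2K^4$ elements and $(8K^3,2K\xi^2)$-represents $P_{z,J}$. A second application shows that $(\mathcal E\mathcal E\mathcal D)_I$ has at most $8K^{10}\le L$ elements and $(128K^7,8K^3\xi^4)$-represents $P_{z,I}$. In particular, it $(L,\eta)$-represents $P_{z,I}$.

By Theorem \ref{compress}, $\mathcal D_I$ represents $P_{z,I}$ with coefficient norm at most $2k$ and error at most
\[
2L^{5/2}\sqrt\eta=2L^3\xi^2\le\xi ,
\]
since $\xi\le L^{-4}$. This proves (\ref{invariant}).

\emph{The final fit.} For heavy $z$, let $f_z$ be the approximation of $P_z$ from $\mathcal D_{[d]}$. Then
\[
\|P_z\otimes P_z-f_z\otimes f_z\|\le\xi+(1+\xi)\xi\le3\xi .
\]
The other components have total weight at most $kw_0=\xi$. Write $\sum_{z\ \mathrm{heavy}}w_zf_z\otimes f_z=c^*\cdot H$. Then $|c^*|_1\le4k^2\le L$ and $\|P^{pair}-c^*\cdot H\|\le\gamma$.

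With polynomially many draws and probability at least $1-\beta/2$, every entry of $\hat\mu$ is within $\gamma$ of its mean, and every entry of $\hat\Gamma_H$ is within $\gamma/L$ of $\Gamma_H$. By Proposition \ref{embed}, $c^*$ is then feasible in line 4 of the algorithm.

For $h=\hat c-c^*$, we have $|h|_1\le2L$ and $|\hat\Gamma_Hh|_\infty\le6\gamma$, so $|\Gamma_Hh|_\infty\le8\gamma$. Since $H$ has at most $L$ elements, Proposition \ref{embed} gives $\|h\cdot H\|\le4L\sqrt\gamma$. Thus $\|\hat c\cdot H-P^{pair}\|\le5L\sqrt\gamma$. The strings have length at most $3K$, so Proposition \ref{rectprop} gives
\[
\|\hat Q-P^{pair}\|\le30KL\sqrt\gamma+\eta\le L^2\sqrt\gamma=2\ve .
\]

\emph{Running time.} The dictionaries are defined recursively, but they can be evaluated by dynamic programming. Every element of $(\mathcal E\mathcal E\mathcal D)_I$ is a tensor product, over consecutive intervals, of at most seven factors. Each factor is a point mass or an element of some $\mathcal D_J$ with $J\subsetneq I$.

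Fix $x\in[m]^d$ and consider the table of prefix probabilities
\[
Q(x_a,\dots,x_{t-1},u),\qquad J=[a,b],\quad Q\in\mathcal D_J,\quad t\in J,\quad u\in[m].
\]
It has at most $K^5$ entries. Fill it in order of increasing $|J|$, and then increasing $t$. The prefix probability of a tensor product is the product of the probabilities of its completed factors and the prefix probability of the factor containing $t$. These numbers are already in the table. Hence each conditional distribution (\ref{rect}) costs $O(mL)$ arithmetic operations.

Entries at position $t$ depend only on $x_1,\dots,x_{t-1}$, so we can also sample one symbol at a time. The same applies to $\hat Q$, using one table for each half of the string.

Every entry is a product of at most $d$ rounded conditional probabilities. It therefore has $O(d\log(K/\eta))$ binary digits, whatever the depth of the recursion. Consequently all linear programs have data and basic solutions of polynomial bit length. There are at most $d^2$ CKPCA steps, and $L$, $1/\eta$ and $1/w_0$ are polynomial in $K$ and $1/\ve$.\qed

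\subsection*{S.5\quad Proofs for Section 4}

\begin{proof}[Proof of Theorem \ref{main}]
Put $d=\lfloor N/2\rfloor$. Let $X$ be the first $d$ words of a document and $X'$ the last $d$. They follow (\ref{model}) with $P_z=p_z^{\otimes d}$. For even $N$, apply Theorem \ref{pairs}.

For odd $N$, run line 1 of Algorithm \ref{alg} on these pairs. Perform the final fit on whole documents, with
\[
H=\{Q\otimes\mathbf 1_u\otimes Q':Q,Q'\in\mathcal D_{[d]},\ u\in[m]\}.
\]
This dictionary has at most $K^3\le L$ elements. It $(L,\gamma)$-represents $P_N$ through $\sum_{z\ \mathrm{heavy}}w_z\,f_z\otimes p_z\otimes f_z$. Since $N\le3K$, the rest of Section S.4 applies unchanged.
\end{proof}

\begin{proof}[Proof of Theorem \ref{transport}(i)]
Obtain $\hat Q$ from Theorem \ref{main} with accuracy $\ve/8$ and failure probability $\beta/2$. Take a fresh document with label $Z$. Let $t$ be uniform on $\{0,\dots,N-1\}$, and let $y$ consist of the first $t$ words. By the chain rule for mutual information,
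\[
E\,\mathrm{KL}\{p_Z\,\|\,P_N(\cdot\mid y)\}=\frac1N\,I(Z;\text{document})\le\frac{\log k}N ,
\]
where $P_N(\cdot\mid y)$ is the law of the next word. By (\ref{normalize}),
\[
E\,\TV\{P_N(\cdot\mid y),\hat Q(\cdot\mid y)\}\le2\,\TV(P_N,\hat Q)\le\ve/4 .
\]
Pinsker's and Jensen's inequalities now show that $q=\hat Q(\cdot\mid y)$ satisfies
\[
E\,\TV(q,p_Z)\le\sqrt{\log k/(2N)}+\ve/4 .
\]
Repeat this with $T$ fresh documents, and let $\hat\vartheta$ be the empirical measure of $q_1,\dots,q_T$. If $\hat w$ denotes the empirical distribution of the hidden labels, then
\[
W(\hat\vartheta,\vartheta)\le\frac1T\sum_{i=1}^T\TV(q_i,p_{Z_i})+\TV(\hat w,w).
\]
Take $T=C\ve^{-2}\{k+\log(1/\beta)\}$ for a large constant $C$. By Hoeffding's inequality and a union bound over subsets of $[k]$, with probability at least $1-\beta/2$ the first term exceeds its mean by at most $\ve/4$ and the second is at most $\ve/2$.
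\end{proof}

\begin{proof}[Proof of Theorem \ref{transport}(ii)]
Let $t=2\lfloor\log_2k\rfloor$, so that $t\ge\log_2k$ and $2t\le m$. A Hamming ball of radius $t/10$ in $\mathbb F_2^t$ has at most $2^{0.47t}$ points. A random subspace of dimension $t/2$ contains a given nonzero word with probability at most $2^{-t/2}$. Hence there is a linear code $\mathcal K$ of dimension $t/2$ whose dual has no nonzero word of weight at most $t/10$.

The balls of radius $t/10$ around $\mathcal K$ cannot cover $\mathbb F_2^t$. So some coset $\mathcal K'$ is at distance greater than $t/10$ from $\mathcal K$.

Identify words with sign vectors $\sigma\in\{\pm1\}^t$ and put $\kappa=20\ve\le1$. On the alphabet $[t]\times\{\pm1\}$, define
\[
p_\sigma(i,s)=\frac{1+\kappa s\sigma_i}{2t}.
\]
Let $\vartheta$ and $\vartheta'$ be the laws of $p_\sigma$ for $\sigma$ uniform on $\mathcal K$ and on $\mathcal K'$. Each has at most $k$ atoms. Since $\TV(p_\sigma,p_{\sigma'})$ is $\kappa/t$ times the Hamming distance, $W(\vartheta,\vartheta')>2\ve$.

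Let $\omega$ be the difference of the two uniform measures on sign vectors, and let $P_N$ and $P_N'$ be the two document laws. The Cauchy--Schwarz inequality under the uniform law on documents gives
\[
\|P_N-P_N'\|^2\le\iint\Big(1+\frac{\kappa^2\langle\sigma,\sigma'\rangle}t\Big)^Nd\omega\,d\omega
=\sum_{j=0}^N\binom Nj\kappa^{2j}\iint\Big(\frac{\langle\sigma,\sigma'\rangle}t\Big)^jd\omega\,d\omega .
\]
The $j$th integral is an average of squared Fourier coefficients of $\omega$ of order at most $j$. These coefficients vanish except at nonzero words of the dual code, and their absolute values are at most $2$. So the integral is zero for $j\le t/10$ and is at most $4$ otherwise.

Put $\theta=30N\kappa^2/t\le12000c_a$, and choose $c_a$ so that $12000c_a\le2^{-20(a+3)}$. Using $\binom Nj\le(3N/j)^j$, we get
\[
\|P_N-P_N'\|^2\le4\sum_{j>t/10}\theta^j\le8\theta^{t/10}.
\]
Therefore
\[
\TV(P_N,P_N')\le\sqrt2\,\theta^{t/20}\le\sqrt2\,k^{-a-3}\le\frac{\sqrt2}{8}\,k^{-a}.
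\]
The laws of $k^a$ documents are thus at distance less than $1/3$. An estimator with the stated guarantee would distinguish them with advantage at least $1/3$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{poisson}]
Split each count by fair binomial thinning. Given the label, this produces two independent Poisson vectors $X$ and $X'$ with the same means, and their sum is the original observation.

Cap every coordinate at $u=\lceil6\Lambda\rceil+\lceil\log_2(4d/\ve)\rceil$. A Poisson variable with mean at most $\Lambda$ reaches $u$ with probability at most $2^{-u}$. So capping changes the pair with probability at most $\ve/2$. The capped pair follows (\ref{model}) with $m=u+1$. Apply Theorem \ref{pairs} with accuracy $\ve/2$, and return the sum of the two halves of a draw from $\hat Q$.
\end{proof}

\section*{References}
\begingroup
\small\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

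Ahmadinejad, A., Kelner, J., Murtagh, J., Peebles, J., Sidford, A. and Vadhan, S. (2020). High-precision estimation of random walks in small space. \emph{FOCS}.

Anandkumar, A., Hsu, D. and Kakade, S. M. (2012). A method of moments for mixture models and hidden Markov models. \emph{COLT}.

Awerbuch, B. and Kleinberg, R. (2008). Online linear optimization and adaptive routing. \emph{J. Comput. System Sci.} 74, 97--114.

Chen, S. and Moitra, A. (2019). Beyond the low-degree algorithm: mixtures of subcubes and their applications. \emph{STOC}.

Cohen, G., Doron, D., Renard, O., Sberlo, O. and Ta-Shma, A. (2021). Error reduction for weighted PRGs against read once branching programs. \emph{CCC}.

Diakonikolas, I. and Kane, D. M. (2020). Small covers for near-zero sets of polynomials and learning latent variable models. \emph{FOCS}.

Diakonikolas, I. and Kane, D. M. (2024). Implicit high-order moment tensor estimation and learning latent variable models. arXiv:2411.15669.

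Do, N. T. and Dao, Q. H. (2026). Optimal recovery from moments and polynomial-time density estimation for Gaussian location mixtures. arXiv:2611.36890.

Fan, Z. and Li, J. (2023). Efficient algorithms for sparse moment problems without separation. \emph{COLT}.

Feldman, J., O'Donnell, R. and Servedio, R. A. (2008). Learning mixtures of product distributions over discrete domains. \emph{SIAM J. Comput.} 37, 1536--1564.

Kleinberg, J. and Sandler, M. (2008). Using mixture models for collaborative filtering. \emph{J. Comput. System Sci.} 74, 49--69.

Li, J., Rabani, Y., Schulman, L. J. and Swamy, C. (2015). Learning arbitrary statistical mixtures of discrete distributions. \emph{STOC}.

Liu, A. and Li, J. (2022). Clustering mixtures with almost optimal separation in polynomial time. \emph{STOC}.

Liu, A. and Moitra, A. (2025). Model stealing for any low-rank language model. \emph{STOC}.

Nigam, K., McCallum, A., Thrun, S. and Mitchell, T. (2000). Text classification from labeled and unlabeled documents using EM. \emph{Machine Learning} 39, 103--134.

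Rabani, Y., Schulman, L. J. and Swamy, C. (2014). Learning mixtures of arbitrary distributions over large discrete domains. \emph{ITCS}.

Regev, O. and Vijayaraghavan, A. (2017). On learning mixtures of well-separated Gaussians. \emph{FOCS}.

Schulz, G. (1933). Iterative Berechnung der reziproken Matrix. \emph{Z. Angew. Math. Mech.} 13, 57--59.

Tian, K., Kong, W. and Valiant, G. (2017). Learning populations of parameters. \emph{NeurIPS}.

Vandermeulen, R. A. and Scott, C. D. (2019). An operator theoretic approach to nonparametric mixture models. \emph{Ann. Statist.} 47, 2704--2733.

Yu, L., Zhu, L., Zhu, R. and Zhu, X. (2023). Corrected kernel principal component analysis for model structural change detection. arXiv:2307.07827.

\endgroup
\end{document}
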